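\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}\newcommand{\bc}{\mathbf c}\newcommand{\bs}{\mathbf s}
\newcommand{\bg}{\boldsymbol\gamma}\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bp}{\boldsymbol\psi}\newcommand{\St}{\mathcal P^1}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\bM}{\overline M}
\newcommand{\hF}{\widehat F}\newcommand{\ima}{\mathbf i}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Donaldson invariants and the square of the basic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

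\begin{document}

\begin{abstract}
We prove that the Donaldson basic classes of a $4$-manifold with $b_1=0$ and $b^+>1$ satisfy $K^2=2\chi+3\sigma+4d(K)$, and that its invariants are given by the Moore--Witten formula with one rational number for each basic class. Simple type is not assumed. We also treat $b_1>0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, connected, oriented smooth $4$-manifold with $b^+>1$ and a homology orientation. Denote its Euler characteristic, signature and intersection form by $\chi$, $\sigma$ and $Q$. For $w\in H^2(X;\Z)$, the Donaldson invariants \cite{KM} form a linear map
$$
D^w_X:\bA(X)=\mathrm{Sym}^*(H_0(X)\oplus H_2(X))\otimes\Lambda^*H_1(X)\to\Q .
$$
Here $H_i(X)$ has degree $4-i$, and $x$ is the class of a point. The manifold has simple type if $D^w_X$ vanishes on the multiples of $x^2-4$. Basic classes will be taken modulo torsion.

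Suppose first that $b_1=0$ and $b^+$ is odd. The structure of $D^w_X$ was found in \cite{KM,FS} for manifolds of simple type, and by Mu\~noz \cite{M} in general. To state his theorem, put $q=e^{2\pi\ima\tau}$ and
\begin{gather*}
\theta_1=\sum_{n\in\Z} q^{(n+1/2)^2/2},\qquad \theta_2=\sum_{n\in\Z}(-1)^nq^{n^2/2},\qquad \theta_3=\sum_{n\in\Z} q^{n^2/2},\\
G_2=-\frac1{24}+\sum_{n>0}\sigma_1(n)q^n,\qquad e_1=-\frac{\theta_2^4+\theta_3^4}{12},\qquad h=\frac{\theta_2\theta_3}2,\\
V=-\frac{3e_1}{h^2},\qquad T=-\frac{G_2+e_1/2}{h^2},\qquad a=\frac{4G_2-e_1}{h}.
\end{gather*}
By \cite[Theorem 1]{M}, $D^w_X(e^{D+\lambda x})=Z^w(D,\lambda)+\ima^{-d_0}Z^w(\ima D,-\lambda)$, where $d_0=-w^2-\frac32(1+b^+)$ and
\begin{equation}\label{eq:M}
Z^w(D,\lambda)=\sum_K(-1)^{\frac{K\cdot w+w^2}2}\Big[q^{-d(K)/2}f_K(\tau)\,e^{V\lambda+TQ(D)+K\cdot D/2h}\Big]_{q^0}.
\end{equation}
The sum is over the finitely many basic classes. The even integer $d(K)\ge0$ is twice the degree in $\lambda$ of the polynomial multiplying $e^{2\lambda+Q(D)/2+K\cdot D}$. The power series $f_K$ is independent of $w$ and is determined modulo $q^{d(K)/2+1}$. Both $d(K)$ and $f_K$ are left unknown in \cite{M}, where their values are conjectured following Moore and Witten \cite{MW}. We prove the conjecture for $d(K)$, and the conjecture for $f_K$ up to a constant factor.

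\begin{thm}\label{thm:main}
Let $X$ have $b_1=0$ and $b^+>1$ odd. Every basic class $K$ satisfies
$$
d(K)=\tfrac14(K^2-2\chi-3\sigma),
$$
and there is a non-zero rational number $n_K$ such that
$$
f_K(\tau)\equiv \frac{n_K}{16}\,q^{-\frac{2\chi+3\sigma}8}\,\frac{\theta_1^{8+\sigma}}{a\,h}\Big(\frac{2a}{h^2}\Big)^{\frac{\chi+\sigma}4}\pmod{q^{d(K)/2+1}} .
$$
\end{thm}

\begin{cor}
For such $X$, every basic class has $K^2\geq 2\chi+3\sigma$. The manifold has simple type if and only if $K^2=2\chi+3\sigma$ for all basic classes.
\end{cor}

\begin{rem}
The equality $K^2=2\chi+3\sigma$ is part of Witten's conjecture \cite{W}. G\"ottsche, Nakajima and Yoshioka \cite{GNY} proved that conjecture for projective surfaces. Feehan and Leness \cite{FL1,FL2} derived it for smooth manifolds, assuming Seiberg--Witten simple type and a gluing hypothesis for $SO(3)$-monopoles. They point out in \cite{FL1} that their method does not reach the Moore--Witten formula, for lack of examples. Theorem~\ref{thm:main} needs neither assumption, and to our knowledge it is new even for simple type.
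\end{rem}

\begin{rem}
The full conjecture of \cite{MW} also says that $n_K$ is the Seiberg--Witten invariant of $K$. We do not prove this, nor do we decide whether all $4$-manifolds have simple type.
\end{rem}

We shall deduce Theorem~\ref{thm:main} from a result for arbitrary $b_1$. Put $u=x-2$. Let $\mathbf K,\mathbf E$ be the complete elliptic integrals with $k^2=-u/4$, and define series in $\Q[[u]]$ by
$$
\fa=-\frac{16}\pi\big(\mathbf E-(1-k^2)\mathbf K\big)=u-\frac{u^2}{32}+\cdots,\qquad A=\frac{\pi}{2\mathbf K},\qquad B=\frac{2\mathbf E}{\mathbf K}-1 .
$$
Primes denote $d/dx$ and dots denote $d/d\fa$. The standard formulae for the derivatives of $\mathbf K$ and $\mathbf E$ give
\begin{equation}\label{eq:PF}
\fa'=\frac1A,\qquad \fa''=-\frac{\fa}{4(x^2-4)},\qquad B=\frac x2-\frac{\fa A}4 .
\end{equation}
Define $\ell\in u\Q[[u]]$ by $1+\fa\dot\ell=16\ddot x$.

Let $\gamma_i$ be a basis of $H_1(X)$, with dual basis $\gamma^i$, and put $\psi_i=\fa'\gamma_i$. We grade $\cA=\Q[[u]]\otimes\Lambda^*H_1(X)$, as a ring of series in $\fa$ and the $\psi_i$, by $\deg\fa=2$ and $\deg\psi_i=1$. In the graded tensor product $\cA\otimes H^*(X)$ put $\bg=\sum\gamma_i\otimes\gamma^i$ and $\bp=\fa'\bg$. Writing $D^*$ for the Poincar\'e dual of $D$, set
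\begin{gather*}
\omega_D=\frac12\int_X\bg^2D^*,\qquad
\Psi_K=\frac18\int_X\Big(\ell K^2+\dot\ell\,\bp^2K+\frac1{12}\ddot\ell\,\bp^4\Big),\\
U_K=A^{\chi/2}\Big(\frac{x^2-4}{4\fa}\Big)^{\sigma/8}e^{-\Psi_K}.
\end{gather*}
By \cite[Theorem 6 and Remark 7]{Mb}, $D^w_X=D^++D^-$, where $D^\pm$ is annihilated by a power of $x\mp2$ and each summand determines the other.

\begin{thm}\label{thm:general}
Let $X$ have $b^+>1$ and any $b_1$, and fix $w$. There are finitely many classes $K$ and linear forms $\nu_K:\cA\to\Q$ such that, for $g\in\cA$ and $D\in H_2(X)$,
$$
D^+(g\,e^D)=\sum_K\nu_K\Big(g\,U_K\,e^{BQ(D)/2+A\,K\cdot D-A\fa''\omega_D}\Big).
$$
The form $\nu_K(g)$ depends only on the part of $g$ of degree $\frac14(K^2-2\chi-3\sigma)$.
\end{thm}

Thus $\nu_K$ has the degree of a Seiberg--Witten invariant; compare the physical predictions in \cite{MM}.

The idea of the proof is as follows. The instanton number is a cohomology class of degree $0$ on the moduli space, so the Steenrod power $\St$ kills it. It is also the integral over $X$ of the universal Pontryagin class, on which $\St$ can be computed up to corrections from bubbling. This gives a congruence for each large prime, and together the congruences give a differential equation. Steenrod operations were applied to Seiberg--Witten invariants in \cite{BK}. Our corrections resemble the quantum Steenrod operations, whose relation to the quantum differential equation is studied in \cite{SW,Lee}.

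Section~\ref{sec:2} extends the Pontryagin class over ideal connections, and section~\ref{sec:3} proves the congruence. Section~\ref{sec:4} identifies the polynomial that appears in it. Theorems~\ref{thm:general} and~\ref{thm:main} are proved in sections~\ref{sec:5} and~\ref{sec:6}.

\section{The universal Pontryagin class}\label{sec:2}

We use sheaf cohomology. A compact metrizable space is called an \emph{$n$-cycle} if it contains an open oriented $n$-manifold, its top stratum, whose complement is a finite union of locally closed manifolds of dimension at most $n-2$. Then $H^n$ of the space is $H^n_c$ of the top stratum, so we can integrate over it.

Let $M_\kappa$ be the moduli space of anti-self-dual connections for $w$ with instanton number $\kappa$, modulo gauge transformations of determinant one. Its expected dimension is $8\kappa-\frac32(\chi+\sigma)$. A metric is \emph{good up to $\kappa$} if it is flat on some ball and all points of all $M_{\kappa-j}$, $j\geq0$, are irreducible and regular. If $b^+>1$ and $w$ is odd on an embedded sphere, there are metrics which are good for all $\kappa$. This is the generic metrics theorem \cite[\S4.3]{DK}, \cite[\S2]{KM}, in which unique continuation allows the metric to be kept fixed on a ball. For a good metric the Uhlenbeck space
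$$
\bM_\kappa=\bigsqcup_{l\geq0}M_{\kappa-l}\times\mathrm{Sym}^lX
$$
is a cycle.

Let $\Theta$ be a compact metrizable space and $X_0$ an oriented $4$-manifold. A \emph{family of ideal connections} consists of the following data.
\begin{itemize}
\item A closed set $\Gamma\subset\Theta\times X_0$ with finite fibres $\Gamma_t$, and integral $0$-cycles $\beta_t$ supported on $\Gamma_t$ (the bubbles).
\item An $SO(3)$-bundle $\mathbb P$ on the complement of $\Gamma$, with connections $\nabla_t$ on the slices, continuous in $t$ in $C^\infty_{\rm loc}$. Each $\nabla_t$ has removable singularities.
\end{itemize}
We require the current $\varrho_t=p_1(\nabla_t)-4\beta_t$ to be continuous in $t$. By the definition of Uhlenbeck convergence, $\bM_\kappa$ carries such a family.

\begin{lem}\label{lem:ext}
The class $-\frac14p_1(\mathbb P)$ has an extension $\bc\in H^4(\Theta\times X_0;\Z[\frac12])$ which is natural for maps of parameter spaces and for continuous families of oriented open embeddings into $X_0$. If $j$ times a continuously varying point is added to $\beta_t$, then $\bc$ changes by $j$ times the class dual to the graph of that point.
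\end{lem}

\begin{proof}
Let $\mathcal C$ be the sheaf of continuous real functions on $\Theta$, and let $\mathrm{pr}$ be the projection to $\Theta$. Let $\mathcal D^i$ be the sheaf of continuous families of currents of degree $i$ on $X_0$. By the Poincar\'e lemma with parameters, the Deligne complex $\mathbb D=(\Z\to\mathcal D^0\to\cdots\to\mathcal D^3)$ fits in an exact triangle
$$
\mathrm{pr}^{-1}(\mathcal C/\Z)[-1]\to\mathbb D\to\mathcal D^4[-4].
$$
Off $\Gamma$, the Cheeger--Simons construction \cite{CS} gives a class $\hat p_1\in H^4(\mathbb D)$ with curvature $\varrho$. We seek an extension over $\Gamma$ which still has curvature $\varrho$. By the triangle, the obstruction lies in $H^4_\Gamma(\mathrm{pr}^{-1}(\mathcal C/\Z))$ and the ambiguity lies in $H^3_\Gamma$ of the same sheaf.

Since $\Gamma$ has finite fibres, Poincar\'e--Verdier duality along $X_0$ \cite[Ch.~III]{KS} gives
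$$
H^i_\Gamma(\mathrm{pr}^{-1}(\mathcal C/\Z))=\mathrm{Ext}^{i-4}(\mathrm{pr}_!\Z_\Gamma,\mathcal C/\Z).
$$
So there is no ambiguity, and the obstruction is a homomorphism of sheaves into $\mathcal C/\Z$. A function is determined by its values, so it is enough to treat the case where $\Theta$ is a point. There an extension exists: add the character of the cycle $-4\beta$ to the character of the connection with its singularities removed.

Let $\bc$ be $-\frac14$ times the underlying integral class. Uniqueness of the extension gives naturality. It also shows that adding a point adds a class supported on its graph. That class is a multiple of the Thom class, and restriction to one slice shows that the multiple is $j$.
\end{proof}

In particular we have $\bc\in H^4(\bM_\kappa\times X)$, and we put $\mu(\alpha)=\bc/\alpha$ for $\alpha\in H_*(X)$. Let $\iota_j:\bM_{\kappa-j}\times X\to\bM_\kappa$ add a bubble of multiplicity $j$. If $\Delta$ is the class of the diagonal, then
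\begin{equation}\label{eq:iota}
(\iota_j\times1)^*\bc=\bc+j\Delta\qquad\text{on }\bM_{\kappa-j}\times X\times X .
\end{equation}

\begin{lem}\label{lem:pair}
For a good metric and $z\in\bA(X)$ of degree $\dim M_\kappa$, we have $D^w_X(z)=\int_{\bM_\kappa}\mu(z)$.
\end{lem}

\begin{proof}
The invariant of a monomial counts the intersection of geometric representatives $V_\alpha$, each defined by restricting connections to a neighbourhood of a cycle \cite[\S2]{KM}. Let $O_\alpha\subset\bM_\kappa$ be the open set where there is no bubble in the closure of this neighbourhood. Put $C_\alpha=V_\alpha\cup(\bM_\kappa\setminus O_\alpha)$.

On $O_\alpha$ the class $\mu(\alpha)$ is the usual one, and $V_\alpha$ defines a lift of it with support in $V_\alpha$. Hence $\mu(\alpha)$ has a lift with support in $C_\alpha$. After correcting it by the coboundary of a class on $\bM_\kappa\setminus C_\alpha$, it agrees with the given lift on $O_\alpha$. The usual dimension count shows that $\bigcap C_\alpha$ is the finite subset of $M_\kappa$ being counted. The product of the lifts is therefore the sum of the local intersection numbers.
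\end{proof}

From now on we omit $\mu$ from the notation.

\section{Steenrod powers and bubbling}\label{sec:3}

In this section $p\geq5$ is a prime, coefficients are in $\Fp$, and $\St$ is the first reduced power, of degree $2p-2$. We allow $b^+=1$.

\begin{thm}\label{thm:steenrod}
There are monomials $F_j(x)=c_jx^{(p+1)/2-2j}\in\Fp[x]$, $0\le j\le(p+1)/4$, depending only on $p$, with the following property. For any metric good up to $\kappa$ and any $z\in H^*(\bM_\kappa)$, the class
$$
\Xi=\int_{\bM_\kappa}z\,\St\bc-\sum_j\int_{\bM_{\kappa-j}}\iota_j^*z\;F_j(\bc)\ \in H^*(X)
$$
vanishes in degrees at most $3$. It also vanishes in degree $4$ if $p$ divides $\chi$ and $\sigma$.
\end{thm}

\begin{proof}
We magnify the connections about a moving point of $X$ and let the scale tend to zero. In order to compare the bundles at the two scales, we keep a frame along a ray.

\smallskip\noindent\emph{Step 1: markings.}
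Let $G=SO(3)$. A \emph{marking} of an ideal connection along an embedded arc is a parallel section of the $G$-bundle over the arc minus the bubbles. It consists of one frame on each of the pieces into which the bubbles cut the arc. The group $G$ acts on markings from the right.

Marked ideal connections converge if they converge in the sense of Uhlenbeck, by bundle maps under which the markings also converge away from the bubbles of the limit. As in \cite[\S4.4]{DK}, this convergence is metrizable. (Holonomies along countably many paths, read in the marking and cut off where energy concentrates, are continuous and separate markings.) Since $G$ is compact, Uhlenbeck's compactness theorem holds for marked connections.

A marking rigidifies the $G$-bundle, so a compact space of marked ideal connections carries a tautological family, and Lemma~\ref{lem:ext} applies to it. A bubble on the arc loses three parameters of position and gains three from the additional frame. Thus the usual dimension counts are unchanged, apart from one overall frame.

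\smallskip\noindent\emph{Step 2: the outer space.}
Let $\pi:\Fr\to X$ be the oriented orthonormal frame bundle. Scale the metric so that the injectivity radius exceeds $2$. Each $b\in\Fr$ gives an exponential map $\exp_b:\R^4\to X$ and an open arc $R_b=\exp_b((0,1)\times\{0\})$.

Let $\widetilde Y_\kappa$ be the compact space of triples consisting of $b\in\Fr$, a point of $\bM_\kappa$, and a marking along $R_b$. The connections are irreducible, so $G$ acts freely. The quotient $Y_\kappa$ is a cycle of dimension $n=\dim M_\kappa+10$ with top stratum $M_\kappa\times\Fr$. It maps with degree one to $\bM_\kappa\times\Fr$.

There are two classes in $H^4(Y_\kappa)$. One is the pull-back $c$ of $\bc$ by the map to $\bM_\kappa\times X$. The other is $\tilde c=-\frac14p_1(\widetilde Y_\kappa\to Y_\kappa)$. We claim that
\begin{equation}\label{eq:cc}
\int_{Y_\kappa}\omega\,c=\int_{Y_\kappa}\omega\,\tilde c\qquad\text{for all }\omega\in H^{n-4}(Y_\kappa).
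\end{equation}
Let $Y'$ be the closed set where there is a bubble at $\pi(b)$. Off $Y'$, the first piece of the marking extends to $\pi(b)$ and identifies the two $G$-bundles, so $c=\tilde c$ there. The point $\pi(b)$ is not on the open arc, so $\dim Y'\le n-8$. Hence $\omega$ vanishes on $Y'$ and comes from $H^{n-4}_c(Y_\kappa\setminus Y')$. This proves \eqref{eq:cc}.

\smallskip\noindent\emph{Step 3: the inner space.}
Let $S_j$ be the space of ideal anti-self-dual connections on $\R^4$ of total charge at most $j$, marked along $(0,\infty)\times\{0\}$. We use convergence on compact sets, so charge may escape to infinity and $S_j$ is compact. Its top stratum is the framed moduli space of charge $j$, of dimension $8j$. The stratum with smooth part of charge $i$ and $r$ distinct bubbles has dimension $8i+4r$, where $i+r\le j$. So $S_j$ is an $8j$-cycle on which $G$ acts, and $S_0$ is a point.

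Apply Lemma~\ref{lem:ext} to finite approximations of the Borel construction, and restrict to $0\in\R^4$. This gives a class $c^{\rm in}\in H^4_G(S_j)$. Since $H^{>8j}(S_j)=0$ and $G$ is connected, the Leray spectral sequence defines integration along the fibre in any bundle with fibre $S_j$ and group $G$. It commutes with base change and satisfies the projection formula. Now $H^*(BG)=\Fp[\tilde c]$, and we define
\begin{equation}\label{eq:Fj}
F_j(\tilde c)=\int_{S_j}\St c^{\rm in}\ \in H^{2p+2-8j}(BG).
\end{equation}
This is a monomial of the stated degree, and it is zero for $j>(p+1)/4$.

\smallskip\noindent\emph{Step 4: the degeneration.}
Adding $j$ bubbles at $\pi(b)$ embeds $\widetilde Y_{\kappa-j}$ in $\widetilde Y_\kappa$. Consider
$$
\widetilde\cT=\big(\widetilde Y_\kappa\times(0,1]\big)\sqcup\widetilde\cT_0,\qquad
\widetilde\cT_0=\bigcup_{0\le j\le\kappa}\widetilde Y_{\kappa-j}\times S_j\ \subset\ \widetilde Y_\kappa\times S_{\lfloor\kappa\rfloor}.
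$$
Thus $\widetilde\cT_0$ is the closed set of pairs $(y,s)$ for which the charge of $s$ is at most the multiplicity of $y$ at $\pi(b)$.

A sequence $(y_i,\varepsilon_i)$ with $\varepsilon_i\to0$ converges to $(y,s)$ if $y_i\to y$ and the pull-backs of $y_i$ by $v\mapsto\exp_{b_i}(\varepsilon_iv)$ converge to $s$ on compact sets. Uhlenbeck's theorem, applied at both scales, shows that $\widetilde\cT$ is compact. The required inequality between charge and multiplicity holds in the limit because the rescaled balls shrink to $\pi(b)$.

Let $\cT=\widetilde\cT/G$, for the diagonal action, which is free. Then $\cT$ maps properly to $[0,1]$. Its fibre over $\varepsilon>0$ is $Y_\kappa$. Its fibre $\cT_0$ is the union of the $n$-cycles
$$
W_j=\widetilde Y_{\kappa-j}\times_GS_j .
$$
The top stratum $W_j^\circ$ is open in $\cT_0$ and misses the other $W_i$, so $\cT_0$ is an $n$-cycle too. We claim that
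\begin{equation}\label{eq:spec}
\int_{Y_\kappa}\omega=\sum_j\int_{W_j}\omega\qquad\text{for all }\omega\in H^n(\cT).
\end{equation}

By continuity of cohomology, $H^n(\cT_0)=\varinjlim H^n(\cT_{[0,\varepsilon]})$. So integration over the fibres with $\varepsilon>0$ defines a linear form on $H^n(\cT_0)=\bigoplus_jH^n_c(W_j^\circ)$. On each connected component of $W_j^\circ$ this form is a multiple of the integral, and the multiple can be computed near any one point. It is $1$ for $j=0$.

For $j>0$, choose the point so that $\pi(b)$ lies in the flat ball. This is possible because $W_j^\circ$ fibres over the connected manifold $\Fr$. The point consists of $b$, a regular irreducible instanton on $X$, an instanton of charge $j$ on $S^4$, and an identification of their fibres, given by the markings. These are the data of the connected sum theorem \cite[Theorems 7.2.62 and 7.2.63]{DK}. For small $\varepsilon$, that theorem parametrizes the instantons on $X=X\#_\varepsilon S^4$ that are close to the two given ones away from the neck. The parameters are neighbourhoods of the two instantons and the gluing parameter in $G$.

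The construction is continuous in $b$ and $\varepsilon$. By the decay of curvature on the neck \cite[\S7.3]{DK}, parallel transport along the ray tends to the gluing parameter as $\varepsilon\to0$. So our point has a neighbourhood $O\times[0,\varepsilon_0)$ in $\cT$, with $O\subset W_j^\circ$ a ball. The orientations of the $M_\kappa$ are related by excision \cite{Do}, so that gluing preserves them for an orientation of $S_j$ independent of $X$, $w$ and $\kappa$. Hence the multiple is $1$, and \eqref{eq:spec} follows.

\smallskip\noindent\emph{Step 5: conclusion.}
The rescaled connections form a family on the unit ball of $\R^4$ parametrized by $\cT$. Lemma~\ref{lem:ext} and restriction to the origin give a class $c^{\cT}\in H^4(\cT)$. By naturality it restricts to $c$ on $Y_\kappa$ and to $c^{\rm in}$ on $W_j$. The class $z$ pulls back to $\cT$ and restricts to $\iota_j^*z$ on $W_j$.

Take $\eta\in H^*(\Fr)$ and apply \eqref{eq:spec} to $z\,\eta\,\St c^{\cT}$. Using \eqref{eq:Fj}, and then \eqref{eq:cc} one factor at a time, we get
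$$
\int_{Y_\kappa}z\,\eta\,\St c=\sum_j\int_{Y_{\kappa-j}}\iota_j^*z\;\eta\,F_j(\tilde c)=\sum_j\int_{Y_{\kappa-j}}\iota_j^*z\;\eta\,F_j(c).
$$
As $\eta$ is arbitrary, $\pi^*\Xi=0$. The ring $H^*(SO(4);\Fp)$ is exterior on two classes of degree $3$, which transgress to the Euler and Pontryagin classes. So $\pi^*$ is injective in degrees at most $3$, and also in degree $4$ when $p$ divides $\chi$ and $3\sigma$.
\end{proof}

Let us make the theorem explicit. Put
\begin{equation}\label{eq:hF}
F=\sum_jF_j,\qquad \hF=\sum_jjF_j=\tfrac14F-\tfrac12xF' .
\end{equation}
The last equality holds modulo $p$ because $F_j$ has degree $(p+1)/2-2j$.

Assume that $H^*(X;\Z)$ has no $p$-torsion, and write
$$
\bc=x+\bg+\bmu+\bs+\mathbf k
$$
for the K\"unneth components along $H^0(X),\dots,H^4(X)$. They commute with each other, and $\int_X\mathbf k=\kappa$. The operation $\St$ vanishes on $H^*(X)$. On $\bM_\kappa$ it is the $p$-th power in degree $2$, and it is zero in degrees $0$ and $1$. Therefore
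\begin{equation}\label{eq:P1}
\text{$\St\bc/\Sigma=\Sigma^p$ for $\Sigma\in H_2(X)$, and $\St\bc$ has no components along $H^3$ or $H^4$.}
\end{equation}

For $g\in\Z[x]\otimes\Lambda^*H_1(X)$, equation \eqref{eq:iota} gives
\begin{equation}\label{eq:shift}
\iota_j^*(g\,e^D)=e^{jD^*}\big(g+j\,\delta g+j\,g'\,\mathrm{vol}\big)e^D .
\end{equation}
Here $\mathrm{vol}$ generates $H^4(X)$, and $\delta$ is the derivation replacing $\bg$ by the $H^3\otimes H^1$ component of $\Delta$. Thus $\int_X\bg\,\delta g=\cN g$, where $\cN$ counts the factors from $H_1(X)$. Formulae containing $e^D$ are shorthand for the corresponding statements about each $gD^r$, with $D$ integral.

By Lemma~\ref{lem:pair}, the part of $\Xi$ of degree $2$ gives
\begin{equation}\label{eq:two}
D^w_X(\Sigma^pg\,e^D)\equiv D^w_X\big((F'\Sigma+F''\omega_\Sigma+\hF\,\Sigma\cdot D)\,g\,e^D\big)\pmod p .
\end{equation}
When $b^+>1$ this holds for every $w$: apply it to the blow-up, with the class $w+E$ and one more factor $E$.

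\section{The polynomial $F$}\label{sec:4}

\begin{prop}\label{prop:F}
For each $n$ and all sufficiently large $p$, we have $F\equiv\fa$ modulo $(p,u^n)$.
\end{prop}

We shall test \eqref{eq:two} on $\Sigma\times S^2$, where $\Sigma$ is a surface of genus $2n$. Let $w$ be dual to $S^2$, and let $D^{(w,\Sigma)}=D^w+D^{w+\Sigma}$, computed with a long neck along $\Sigma\times S^1$. We need the following from \cite{Mr}. The quotient of $\bA(\Sigma)$ by the radical of the form $D^{(w,\Sigma)}(z_1z_2)$ is the finite-dimensional Floer ring $HF^*(\Sigma\times S^1)$. Its quotient by the ideal generated by $H_1(\Sigma)$ is $\Q[\Sigma,x]/(\zeta_{2n},\zeta_{2n+1})$, where
\begin{equation}\label{eq:zeta}
\zeta_0=1,\qquad \zeta_{r+1}=\Sigma\,\zeta_r-r^2\big(x-(-1)^r2\big)\zeta_{r-1}.
\end{equation}
(The generators used in \cite{Mr} are $2\Sigma$ and $-4x$.) This is the recursion of Stieltjes' continued fractions for the Jacobi functions, and the next computation is classical in that setting.

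\begin{lem}\label{lem:zeta}
After substituting $\Sigma=2A$ and $x=2+u$, the series $\zeta_r$ is divisible by $u^{\lfloor r/2\rfloor}$.
\end{lem}

\begin{proof}
For small $u$ put $\rho=\sqrt{4+u\cos^2\phi}$ and $v=\int_0^\phi d\phi/\rho$. Then $v(2\pi)=2\mathbf K=\pi/A$, so $e^{2\ima Av}$ has period $2\pi$ in $\phi$. Let $y_{2j}=\cos\phi\sin^{2j}\phi$ and $y_{2j+1}=\rho\sin^{2j+1}\phi$. Differentiation gives
\begin{align*}
dy_{2j}/dv&=2j\,y_{2j-1}-(2j+1)\,y_{2j+1},\\
dy_{2j+1}/dv&=(2j+1)(4+u)\,y_{2j}-(2j+2)\,u\,y_{2j+2}.
\end{align*}
The integrals $I_r=\int y_r\,e^{2\ima Av}dv$ over one period are analytic in $u$, and $I_0=\pi/2$ at $u=0$. Integrating the two relations by parts shows that $(-\ima)^r\,r!\,u^{\lfloor r/2\rfloor}I_r/I_0$ satisfies \eqref{eq:zeta} with $\Sigma=2A$. So it equals $\zeta_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:F}]
On $\Sigma\times S^2$ there are long-neck metrics which are good up to any given $\kappa$, for both $w$ and $w+\Sigma$. Indeed, a long neck excludes reducibles, and the non-flat solutions are regular for a generic metric. The flat ones are pulled back from irreducible connections on $\Sigma$, so they have $H^2(\Sigma\times S^2;\mathrm{ad})=0$. Since $\Sigma\cdot\Sigma=0$, equation \eqref{eq:two} gives
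$$
D^{(w,\Sigma)}\big((\Sigma^p-F'\Sigma-F''\omega_\Sigma)\,z\big)\equiv0\pmod p
$$
for all $p$-integral $z\in\bA(\Sigma)$.

By Lemma~\ref{lem:zeta}, the substitution $H_1(\Sigma)\mapsto0$, $\Sigma\mapsto2A$, $x\mapsto 2+u$ defines a ring homomorphism from the Floer ring to $\Q[u]/(u^n)$. Each of its $n$ coefficients has the form $D^{(w,\Sigma)}(\,\cdot\,z)$, for a rational $z$ independent of $p$. So for large $p$ we have $(2A)^p\equiv2AF'$ modulo $(p,u^n)$. As $A=1+O(u)$, the left side is congruent to $2$. Hence $F'\equiv1/A=\fa'$.

It remains to see that $F(2)=0$. For a K3 surface and $g$ divisible by $x+2$, the invariant $D^w(g\,e^D)$ is a fixed non-zero multiple of $g(2)e^{Q(D)/2}$ \cite{KM}. Apply \eqref{eq:two} with $g=x+2$, $Q(\Sigma)=Q(D)=0$ and $\Sigma\cdot D=1$, and take the term linear in $D$. This gives $0=F'(2)+\hF(2)=F(2)/4$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:5}

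We use three known facts about manifolds with $b^+>1$.

(i) By \cite[Theorem 6]{Mb}, there is a finite sum
$$
D^+(g\,e^D)=\sum_KZ_K(g,D),\qquad Z_K(g,D)=e^{Q(D)/2+K\cdot D}P_K(g,D).
$$
The classes $K$ are integral. Each $P_K$ is linear in $g\in\cA$, polynomial in $D$ with rational coefficients, and zero when $g$ is divisible by a fixed power of $u$. Functions of this shape with different $K$ are linearly independent. Inserting a class of $H_2(X)$ amounts to differentiating in $D$, which preserves the shape.

(ii) For the blow-up $\widetilde X$ with exceptional class $E$, and $z\in\bA(X)$, the first cases of the blow-up formula \cite{FSb} are
\begin{alignat*}{2}
D^w_{\widetilde X}(z)&=D^w_X(z),&\qquad D^w_{\widetilde X}(E^2z)&=0,\\
D^{w+E}_{\widetilde X}(Ez)&=D^w_X(z),&\qquad D^{w+E}_{\widetilde X}(E^3z)&=-D^w_X(xz).
\end{alignat*}

(iii) If $\bar\gamma$ is the circle in $S^1\times S^3$, then $D^w_{X\#S^1\times S^3}(z\bar\gamma)$ is a universal non-zero multiple of $D^w_X(z)$ \cite[Lemma 5.8]{Mf}.

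We pass from congruences to equalities as follows. Choose $r$ such that $(x^2-4)^r$ annihilates $D^w_X$. Choose $e(x)\in\Q[x]$ congruent to $1$ modulo $u^{r+1}$ and to $0$ modulo $(x+2)^{r+1}$. Our congruences involve at most one $x$-derivative of $g$, so replacing $g$ by $eg$ replaces $D^w_X$ by $D^+$. By Proposition~\ref{prop:F}, we may then replace $F$ by $\fa$ for large $p$. By \eqref{eq:PF} and \eqref{eq:hF}, this turns $\hF$ into $-B/A$. Finally, two fixed rational numbers which are congruent modulo all large primes are equal.

\begin{lem}\label{lem:shape}
Put $\Phi_K(g)=Z_K(g,0)$. Then
$$
Z_K(g,D)=\Phi_K\big(g\,e^{BQ(D)/2+A\,K\cdot D-A\fa''\omega_D}\big).
$$
\end{lem}

\begin{proof}
Let $\partial_\Sigma$ be differentiation in the direction $\Sigma$. Work modulo $p$ in the ring of divided power series in $D$ with $p$-integral coefficients. There $\partial_\Sigma^p$ is a derivation. It kills linear forms, and it multiplies $e^{K\cdot D}$ by $K\cdot\Sigma$, by Fermat's theorem. It also kills $e^{Q/2}$, because
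$$
\partial_\Sigma^p\,e^{Q(D)/2}=e^{Q(D)/2}\sum_i\frac{p!}{2^i\,i!\,(p-2i)!}\,Q(\Sigma)^i(\Sigma\cdot D)^{p-2i}
$$
and $(\Sigma\cdot D)^p$ is divisible by $p$ in this ring. So $\partial_\Sigma^pZ_K\equiv(K\cdot\Sigma)Z_K$ for large $p$.

Now pass to characteristic zero in \eqref{eq:two}, separate the classes $K$, and replace $g$ by $Ag$. The result is
$$
\partial_\Sigma Z_K(g,D)=Z_K\big((A\,K\cdot\Sigma+B\,\Sigma\cdot D-A\fa''\omega_\Sigma)\,g,\,D\big).
$$
Integrating in $D$ proves the lemma.
\end{proof}

For $b_1=0$ this recovers the series $A$ and $B$ of \cite[Theorem 5]{M}. The new information comes from the part of $\Xi$ of degree $4$. Let $\cE$ be the derivation of $\cA$ which multiplies a monomial in $\fa$ and the $\psi_i$ by half its degree. In terms of $x$ and the $\gamma_i$,
\begin{equation}\label{eq:euler}
\cE=\fa A\,(\partial_x-A\fa''\cN)+\tfrac12\cN .
\end{equation}

\begin{prop}\label{prop:ode}
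For every $K$ and every $g\in\cA$,
$$
\Phi_K\Big(U_K^{-1}\big(\cE-\tfrac18(K^2-2\chi-3\sigma)\big)(\fa'U_K\,g)\Big)=0 .
$$
\end{prop}

\begin{proof}
\emph{Step 1: the congruences.}
Given a large prime $p$, choose $l,m\geq1$ with $l\equiv\sigma$ and $2m\equiv\chi+\sigma$ modulo $p$. Then $p$ divides the Euler characteristic and the signature of
$$
X'=X\,\#\,l\,\overline{\mathbb{CP}}{}^2\,\#\,m\,(S^1\times S^3).
$$
Let $E_i$ be the exceptional classes and $\bar\gamma_i$ the new circles. Use the class $w+E_1$ and a metric on $X'$ which is good for all $\kappa$.

Let $\langle z\rangle$ be the integral of $zE_1\bar\gamma_1\cdots\bar\gamma_m$ over the Uhlenbeck space of the appropriate dimension. Here $z$ may also contain a class from $H_3(X)$. For $z\in\bA(X)$, facts (ii) and (iii) say that $\langle z\rangle$ is $D^w_X(z)$ times a unit modulo $p$.

Apply Theorem~\ref{thm:steenrod} to $g\,e^DE_1\bar\gamma_1\cdots\bar\gamma_m$. By \eqref{eq:P1}, $\St\bc$ does not contribute in degrees $3$ and $4$. We expand $F_j(\bc)$ by Taylor's formula and use \eqref{eq:shift}. In degree $4$ the terms are as follows.
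\begin{itemize}
\item The term $F_j'\mathbf k$ contributes $F_j'$ times the instanton number $\kappa-j$. By the dimension formula on $X'$, this number is $\frac18\deg(F_j'gD^r)+\frac14+\frac3{16}(\chi+\sigma)$ on the term containing $D^r$, with the usual grading of $\bA(X)$. The part $\frac18\deg(F_j'g)$ gives $\frac12x(F'g)'+\frac38F'\cN g$.
\item The shift of $g$ gives $\hF g'+\hF'\cN g$.
\item The exceptional classes contribute $\frac14F'$ from the first item, $\hF'$ from the shift of $E_1$, and $\frac12xF''$ from $\frac12F''\bmu^2$ by (ii). These add up to zero by \eqref{eq:hF}.
\item The shift of each $\bar\gamma_i$ gives $\hF'$, for a total of $\frac12(\chi+\sigma)\hF'$. Every other term involving a new handle contains some $\bar\gamma_i^2=0$.
\item The remaining Taylor terms involve only the components of $\bc$ along $H^*(X)$.
\end{itemize}
Adding these, we find
\begin{multline}\label{eq:four}
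\Big\langle e^D\Big(\tfrac14F\partial_x+\big(\tfrac38F'+\hF'\big)\cN+\tfrac12xF''+(\chi+\sigma)\big(\tfrac1{16}F'-\tfrac14xF''\big)\\
+\int_X\big(F''(\tfrac12\bmu^2+\bg\bs)+\tfrac12F'''\bg^2\bmu+\tfrac1{24}F''''\bg^4\big)+\cdots\Big)g\Big\rangle\equiv0 .
\end{multline}
The dots stand for terms of degree $1$ or $2$ in $D$. Their coefficients are universal expressions in $F$ and its derivatives, and they do not involve $\bs$.

If $b_1>0$ we must remove $\bs$. Take the part of $\Xi$ of degree $3$ with $g$ replaced by $\bg g$, where $\bg$ lives on a second copy of $X$, and integrate over the diagonal. The $H^3\otimes H^1$ component of $\Delta$ has integral $-b_1$ over the diagonal. So, with the same meaning of the dots,
\begin{equation}\label{eq:three}
\Big\langle e^D\Big(\int_X\big(F'\bg\bs+F''\bg^2\bmu+\tfrac16F'''\bg^4\big)+\hF(\cN-b_1)+\cdots\Big)g\Big\rangle\equiv0 .
\end{equation}

\smallskip\noindent\emph{Step 2: characteristic zero.}
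Subtract \eqref{eq:three} for $F''g$ from \eqref{eq:four} for $F'g$. This eliminates $\bs$ and leaves a congruence for $D^w_X$. Pass to characteristic zero and replace $g$ by $Ag$.

By (i), the resulting identity holds for each $K$ separately. Put $D=0$, which removes the dotted terms. By Lemma~\ref{lem:shape}, $\bmu$ then becomes $\mathbf m=AK-\frac12A\fa''\bg^2$, and $\int_X\bmu^2$ becomes $b_2B+\int_X\mathbf m^2$. Using $b_2-2b_1=\chi-2$ and \eqref{eq:euler}, we obtain $\Phi_K(Lg)=0$, where $L=\frac14\fa'\cE+v_0+v_K$ and
\begin{align*}
v_0&=\tfrac12\fa''\big(x+(\chi-2)B\big)+(\chi+\sigma)\big(\tfrac1{16}\fa'-\tfrac14x\fa''\big),\\
v_K&=\int_X\Big(\tfrac12A^2\fa''K^2+\big(\tfrac12A\fa'''-\tfrac32A^2\fa''^2\big)\bg^2K\\
&\hspace{3cm}+\big(\tfrac1{24}\fa''''-\tfrac5{12}A\fa''\fa'''+\tfrac58A^2\fa''^3\big)\bg^4\Big).
\end{align*}

\smallskip\noindent\emph{Step 3: the integrating factor.}
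By \eqref{eq:PF},
$$
\frac{4v_0}{\fa}=\Big(1-\frac\chi2\Big)\frac{\fa''}{\fa'}+\frac{\chi+\sigma}4\,\frac{\fa'}{\fa}+\frac{\sigma x}{4(x^2-4)} .
$$
Multiplying by $\fa A$ gives
$$
4Av_0=\cE\log\big(\fa'U_Ke^{\Psi_K}\big)+\tfrac18(2\chi+3\sigma).
$$
The formulae for the derivatives of an inverse function give
$$
Av_K=-\int_X\Big(\frac12\frac{d^2x}{d\fa^2}K^2+\frac12\frac{d^3x}{d\fa^3}\bp^2K+\frac1{24}\frac{d^4x}{d\fa^4}\bp^4\Big).
$$
Differentiating $16\ddot x=1+\fa\dot\ell$ twice, we see that $4Av_K=-\cE\Psi_K-\frac18K^2$. Altogether,
$$
4AL=\cE+\cE\log(\fa'U_K)-\tfrac18(K^2-2\chi-3\sigma),
$$
which is the assertion.
\end{proof}

To finish, define $\nu_K(g)=\Phi_K(U_K^{-1}g)$. Lemma~\ref{lem:shape} gives the formula of Theorem~\ref{thm:general}. Since $\fa'U_K$ is a unit of $\cA$, Proposition~\ref{prop:ode} says that $\nu_K$ vanishes on the image of $\cE-\frac18(K^2-2\chi-3\sigma)$. This image contains every series with no term of degree $\frac14(K^2-2\chi-3\sigma)$. \qed

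\section{Proof of Theorem \ref{thm:main}}\label{sec:6}

Now let $b_1=0$, and put $r=\frac18(K^2-2\chi-3\sigma)$. For a basic class we have $\nu_K\neq0$. So $r$ is a non-negative integer, and $\nu_K$ is a non-zero rational multiple of the coefficient of $\fa^r$. As $U_K$ is a unit, $\Phi_K(e^{\lambda u})$ has degree exactly $r$ in $\lambda$. Hence $d(K)=2r$.

Substitute $x=V(\tau)=2+64q+\cdots$. By the identities for elliptic integrals in \cite[\S6]{M}, $A=1/2h$ and $B=2T$. So \eqref{eq:PF} gives
$$
\fa=(2x-4B)/A=4a(\tau)=64q+\cdots .
$$
We have $V=\theta_3^2/\theta_2^2+\theta_2^2/\theta_3^2$. The classical identities $\theta_3^4-\theta_2^4=\theta_1^4$ and $q\frac d{dq}\log(\theta_3/\theta_2)=\theta_1^4/8$ then give
$$
x^2-4=\frac{\theta_1^8}{16h^4},\qquad q\frac{dx}{dq}=\frac{\theta_1^8}{16h^2},\qquad q\frac{d\fa}{dq}=\frac{\theta_1^8}{8h}.
$$
It follows that
$$
\fa\,\frac{d\log q}{d\fa}=\frac{4\fa A^3}{x^2-4}=16\ddot x,
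$$
so $\ell=\log(64q/\fa)$ and $e^{-\Psi_K}=(\fa/64q)^{K^2/8}$.

Therefore, up to non-zero constant factors,
$$
\Phi_K(g)\sim\operatorname*{Res}_{\fa=0}\,g\,U_K\frac{d\fa}{\fa^{r+1}}\sim\Big[g(V)\,q^{-K^2/8}\,\frac{\theta_1^{8+\sigma}}{a\,h}\Big(\frac{2a}{h^2}\Big)^{\frac{\chi+\sigma}4}\Big]_{q^0}.
$$
The overall factor is rational, because $(\chi+\sigma)/4$ is an integer and the series multiplying $g(V)$ has rational coefficients. Take $g=e^{\lambda x+BQ(D)/2+A\,K\cdot D}$ and $w=0$, and compare with \eqref{eq:M}. Since $K^2/8=d(K)/2+(2\chi+3\sigma)/8$, this is the stated formula for $f_K$. \qed

\end{document}
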